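# Distance labels of size Õ(n^{1/3}) for planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We label the vertices of any unweighted undirected $n$-vertex planar graph with $O(n^{1/3}\log^3 n)$ bits each, so that the exact distance between two vertices can be computed from their labels alone. The best previous bound was $O(\sqrt n)$. Our bound matches the $\Omega(n^{1/3})$ lower bound of Gavoille, Peleg, Pérennes and Raz up to logarithmic factors, closing a polynomial gap open since 2001. It extends to graphs of bounded genus. We also show that $\tilde\Theta(\sqrt D)$ bits are necessary and sufficient to report distances up to $D$ in planar graphs with positive integer edge lengths.

## 1. Introduction

A *distance labeling scheme* for a graph class assigns a bit string to each vertex of each graph in the class. A decoder that does not know the graph must compute $d(u,v)$ from the labels of $u$ and $v$. The size of the scheme is the maximum label length. All graphs here are simple and undirected, and logarithms are to base 2.

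### Previous results

Gavoille, Peleg, Pérennes and Raz [GPPR] proved that unweighted planar graphs have labels of $O(\sqrt n\log n)$ bits and require $\Omega(n^{1/3})$ bits. Gawrychowski and Uznański [GU] improved the upper bound to $O(\sqrt n)$, the best bound known before this paper. With polynomially bounded edge weights the answer is $\Theta(\sqrt n\log n)$ [GPPR, AD].

Abboud, Gawrychowski, Mozes and Weimann [AGMW] showed that the usual counting method cannot improve the exponent of the unweighted lower bound. They also gave $\tilde O(\sqrt k)$-bit labels for $k\times k$ unit-Monge matrices. In November 2026, Rotbart and Weimann [RW] obtained $O(n^{1/3}\log^2 n)$ bits in the special case where only the vertices of *one face* receive labels. They describe the general gap as one of the most interesting open problems in distance labeling.

### New results

**Theorem 1.** Unweighted $n$-vertex planar graphs have an exact distance labeling scheme of size $O(n^{1/3}\log^3 n)$. The labels can be constructed deterministically in polynomial time, and decoded in time linear in their length.

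The optimal size is therefore $\tilde\Theta(n^{1/3})$. The exact power of the logarithm remains open.

**Theorem 2.** For every integer $D\ge1$, planar $n$-vertex graphs with positive integer edge lengths have labels of $O(\sqrt D\,\log^5(nD))$ bits from which one can decide whether $d(u,v)\le D$ and, if so, compute $d(u,v)$. For $n\ge D$, any such scheme needs $\Omega(\sqrt D)$ bits.

**Theorem 3.** For every fixed $g$, unweighted $n$-vertex graphs of Euler genus at most $g$ have an exact distance labeling scheme of size $O_g(n^{1/3}\log^3 n)$.

The three upper bounds are new. The lower bound in Theorem 2 comes from the known grid construction [GPPR, AD], which we include for completeness.

### Method and credit

Our use of a bound on a total echoes the diameter algorithms of Duraj, Konieczny and Potępa [DKP]. They compress the balls of a graph by grouping sets with the same coarse trace, and they bound only the *total* of the resulting differences rather than each difference. In the geometric case they keep the sets in segment trees whose equal subtrees are recognized by short names.

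We work with the *profile* of a vertex, its vector of distances to a $k$-vertex shortest path. On each node of a segment tree over the path, we group the profiles by a coarse trace and bound the total number of exceptions. This cuts every profile into $\tilde O(\sqrt k)$ named pieces, each either a single position or shared with many other profiles (Lemma 5).

Names do not yet give labels, because the decoder does not know what they stand for. Our main new step, Lemma 6, shows that each vertex needs to understand only $\tilde O(\sqrt k)$ names, and needs only one number for each. Hence distances through a $k$-vertex shortest path cost $\tilde O(\sqrt k)$ bits. Every planar graph has a balanced separator made of three such paths and at most $n/k$ further vertices. Taking $k\approx n^{2/3}$ gives Theorem 1.

The planarity property we use is a form of the forbidden alternation of Li and Parter [LP]. Mozes, Wallheimer and Weimann [MWW] used binary trees of named subpatterns for centralized compression. Fredslund-Hansen, Mozes and Weimann [FMW] counted facial patterns using the cyclic order and the fact that different patterns with equal sums must cross. We use both of those observations. Apart from standard facts on separators and surface embeddings, stated where needed, the proofs are self-contained.

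## 2. Admissible families

Sections 2–5 involve no graphs. Let $k=2^L$ with $L\ge1$, and let $X=\{0,\dots,k-1\}$. We use both the linear and the cyclic order on $X$.

A function $\varphi:X\to\mathbb R$ is *unimodal* if there are no four distinct positions $a,b,c,d$, in this cyclic order, with
$$\max\{\varphi(a),\varphi(c)\}<\min\{\varphi(b),\varphi(d)\}.\tag{1}$$
Unimodality is preserved by negation and by adding a constant.

A finite set $\mathcal F$ of functions $X\to\mathbb Z$ is *admissible* if:

* **(A1)** $|f(i+1)-f(i)|\le1$ for all $f\in\mathcal F$ and $0\le i<k-1$;
* **(A2)** $f-g$ is unimodal for all $f,g\in\mathcal F$.

A *rise* of $\varphi$ is a pair $i,i+1$ with $\varphi(i)<\varphi(i+1)$. A *fall* is a pair with the opposite strict inequality.

**Lemma 4.** For a unimodal function, there are no three disjoint intervals of $X$ that each contain both a rise and a fall.

*Proof.* Suppose there are. After negating $\varphi$ if necessary, the middle interval contains a fall before a rise. So there are $i_1<i_2<i_3<i_4$ at which a rise, a fall, a rise and a fall begin. Let $b$ maximize $\varphi$ on $(i_1,i_2]$, let $c$ minimize it on $(i_2,i_3]$, let $d$ maximize it on $(i_3,i_4]$, and let $a$ minimize it on $\{i_1,i_4+1\}$. These positions satisfy (1). ∎

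**Blocks and patterns.** A *block* is an interval $[j2^s,(j+1)2^s)\subseteq X$ with $0\le s<L$. The blocks are the non-root nodes of the segment tree on $X$, and every position lies in exactly $L$ blocks. For a block $I$, write $\ell=\min I$. The *pattern* of $f$ on $I$ is the function
$$f_I:I\to\mathbb Z,\qquad f_I(i)=f(i)-f(\ell).$$

**Checkpoints.** Fix a block $I$. Walk once around the cycle, starting just after $I$. This walk defines a linear order $\prec$ on $X\setminus I$. The siblings of $I$ and of its non-root ancestors partition $X\setminus I$ into $h\le L$ blocks. List them in the order of the walk as
$$B_1\prec B_2\prec\dots\prec B_h,$$
and let $z_j$ be the last position of $B_j$. We call $z_1,\dots,z_h$ the *checkpoints* of $I$.

**Typical functions.** For $f\in\mathcal F$ and a checkpoint $z$ of $I$, define the set of *witnesses*
$$W(f,I,z)=\{g\in\mathcal F:\ g_I=f_I\ \text{ and }\ g(z)-g(\ell)\ge f(z)-f(\ell)\}.$$
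Thus a witness, when shifted to agree with $f$ on $I$, is at least as large as $f$ at $z$.

Given weights $w:\mathcal F\to\mathbb R_{\ge0}$, we call $f$ *typical on $I$* if $W(f,I,z)$ has total weight at least $1$ for every checkpoint $z$ of $I$. Increasing weights preserves typicality.

## 3. Every function is typical on all but a few blocks

**Lemma 5.** An admissible family $\mathcal F$ of $N\ge1$ functions has weights with
$$w(\mathcal F)\le\sqrt k\,(1+\log N)$$
such that every $f\in\mathcal F$ is atypical on at most $4L(L+3)\sqrt k$ blocks.

*Proof.* We first bound a total. Take a nonempty subfamily $\mathcal G$ of size $M$. Put $\tau=M/\sqrt k$. Give each member of $\mathcal G$ weight $1/\tau$, and all other functions weight $0$. The total weight is $\sqrt k$. A function is typical on $I$ exactly when it has at least $\tau$ witnesses in $\mathcal G$ at every checkpoint.

Fix a block length $\lambda$. For each block $I$ of that length, partition $\mathcal G$ into *groups* according to the net change $f(\max I)-f(\min I)$. By (A1), each block has fewer than $2\lambda$ groups. So there are at most $2k$ groups over all blocks of length $\lambda$.

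Partition each group into *classes* according to the pattern on $I$, and mark one largest class in each group. Every atypical pair $(f,I)$ with $f\in\mathcal G$ and $|I|=\lambda$ is of one of three kinds.

1. *The function $f$ is in a marked class.* Fix the class and a checkpoint $z$. Among the members with fewer than $\tau$ witnesses at $z$, if there are any, take one minimizing $f(z)-f(\ell)$. All these members are its witnesses, so there are fewer than $\tau$ of them. Over all checkpoints, this kind contributes at most $L\tau$ pairs per group.

2. *The group of $f$ has fewer than $2\tau$ members.* This kind contributes at most $2\tau$ pairs per group.

3. *The group has at least $2\tau$ members and the class of $f$ is unmarked.* That class contains at most half of the group. So at least $\tau$ functions $g\in\mathcal G$ have the same net change as $f$ but a different pattern. For each such $g$, the difference $f-g$ is nonconstant on $I$ and has equal values at the two ends. It therefore has a rise and a fall in $I$. By Lemma 4, each ordered pair $(f,g)$ does this in at most two blocks of length $\lambda$. This kind contributes at most $2M^2/\tau$ pairs in total.

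The number of atypical pairs for one length is thus at most
$$2k(L+2)\tau+2M^2/\tau=2(L+3)M\sqrt k.$$
There are $L$ lengths. By Markov's inequality, at least half of the members of $\mathcal G$ are atypical on at most $4L(L+3)\sqrt k$ blocks.

Start with $\mathcal G=\mathcal F$, remove these members, and repeat on the rest. After at most $1+\log N$ rounds nothing remains. Let $w$ be the sum of the weights used in all rounds. Under $w$, each function remains typical wherever it was typical in the round that removed it. ∎

## 4. Few patterns matter to any one function

For $p,q:X\to\mathbb Z$, let $m(p,q)$ be the leftmost minimizer of $p+q$. The next lemma assumes nothing about $p$.

**Lemma 6.** Let $\mathcal F$ be admissible, with arbitrary nonnegative weights $w$, and let $p:X\to\mathbb Z$. For each block $I$, let
$$R_p(I)=\{q_I:\ q\in\mathcal F,\ q\text{ is typical on }I,\ m(p,q)\in I\}.$$
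Then
$$\sum_I\max\{0,\ |R_p(I)|-L\}\ \le\ L(L+1)\,w(\mathcal F).$$

*Proof.* Replace $p(i)$ by $p(i)+i/k$. For every $g\in\mathcal F$, the values of $p+g$ are now distinct multiples of $1/k$, and its unique minimizer is $m(p,g)$.

For a block $I$ and $g\in\mathcal F$, put
$$F_g=p+g-\min_I(p+g),\qquad \operatorname{Neg}(g)=\{y\in X:F_g(y)<0\}\subseteq X\setminus I.$$
Both depend on $I$. We say that $I$ *charges* $g$ if $\operatorname{Neg}(g)$ is contained in a single one of the blocks $B_1,\dots,B_h$ associated with $I$. This includes the case $\operatorname{Neg}(g)=\varnothing$.

**Step 1: each $g$ is charged by at most $L(L+1)$ blocks.**

Let $m=m(p,g)$, and suppose that $I$ charges $g$. If $\operatorname{Neg}(g)$ is empty, then $m\in I$. Otherwise $m\in\operatorname{Neg}(g)\subseteq B_j$ for some $j$, and $I$ contains the minimizer of $p+g$ on $X\setminus B_j$.

Only $L$ blocks contain $m$. So $I$ contains one of at most $L+1$ positions determined by $p$ and $g$. Each position lies in $L$ blocks, which proves the claim.

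Call a pattern $\sigma\in R_p(I)$ *paid* if the functions that have pattern $\sigma$ on $I$ and are charged by $I$ have total weight at least $1$. By Step 1, the number of paid patterns, summed over all blocks, is at most $L(L+1)w(\mathcal F)$. It remains to show that each block has at most $L$ unpaid patterns. Fix $I$ from now on.

**Step 2: assign an index $j(\sigma)\in\{1,\dots,h-1\}$ to each unpaid pattern $\sigma$.**

Choose $q\in\mathcal F$ that is typical on $I$, with $q_I=\sigma$ and $m(p,q)\in I$. Then
$$F_q\ge0\quad\text{on all of }X.\tag{2}$$
For each $j\in\{1,\dots,h\}$, the set $W(q,I,z_j)$ has weight at least $1$. Since $\sigma$ is unpaid, this set contains a function $g_j$ that $I$ does not charge.

The functions $g_j$ and $q$ have the same pattern on $I$, so
$$F_{g_j}-F_q=\bigl(g_j-g_j(\ell)\bigr)-\bigl(q-q(\ell)\bigr).$$
This difference is unimodal and vanishes on $I$. By the definition of a witness,
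$$F_{g_j}(z_j)\ge F_q(z_j).\tag{3}$$

By (2) and (3), $z_j\notin\operatorname{Neg}(g_j)$. Nor can $\operatorname{Neg}(g_j)$ contain positions $y\prec z_j\prec y'$. If it did, $F_{g_j}-F_q$ would be negative at $y$ and $y'$ and nonnegative at $z_j$ and $\ell$, contradicting unimodality.

So $\operatorname{Neg}(g_j)$ lies entirely on one side of $z_j$. It also meets at least two of $B_1,\dots,B_h$, because $g_j$ is not charged. Hence exactly one of the following holds.

* *The index $j$ is early:* $\operatorname{Neg}(g_j)$ lies before $z_j$. Then $j\ge2$, and $\operatorname{Neg}(g_j)$ contains a position $y\preceq z_{j-1}$.
* *The index $j$ is late:* $\operatorname{Neg}(g_j)$ lies after $z_j$. Then $j\le h-2$, and $\operatorname{Neg}(g_j)$ contains a position $y\succ z_{j+1}$.

The index $1$ must be late and the index $h$ must be early. Choose $j=j(\sigma)$ such that $j$ is late and $j+1$ is early. For this index,
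$$F_{g_{j+1}}\text{ is negative at some position }\preceq z_j,\qquad F_{g_j}\text{ is negative at some position }\succ z_{j+1}.\tag{4}$$

**Step 3: different unpaid patterns get different indices.**

Suppose that unpaid patterns $\sigma\ne\sigma'$ have the same index $j$. If $g$ has pattern $\sigma$ and $g'$ has pattern $\sigma'$, then the restriction $\delta$ of $F_g-F_{g'}$ to $I$ depends only on $\sigma$ and $\sigma'$. It is nonconstant because $\sigma\ne\sigma'$. Moreover $\min\delta\le0\le\max\delta$, because both $F_g$ and $F_{g'}$ have minimum $0$ on $I$.

All values are multiples of $1/k$, so one of the numbers $\theta=\pm1/(2k)$ lies strictly between $\min\delta$ and $\max\delta$. Exchanging $\sigma$ and $\sigma'$ negates $\delta$ and $\theta$. We may therefore assume that there are $a<b$ in $I$ with $\delta(a)<\theta<\delta(b)$.

For every $g$ with pattern $\sigma$, every $g'$ with pattern $\sigma'$, and all $y\preceq y'$ outside $I$, we then have
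$$(F_g-F_{g'})(y)<\theta\quad\Longrightarrow\quad(F_g-F_{g'})(y')<\theta.\tag{5}$$
Indeed, the difference never equals $\theta$, so a failure of (5) would make $a,b,y,y'$ satisfy (1).

Let $q,g_j,g_{j+1}$ be the functions chosen for $\sigma$, and $q',g'_j,g'_{j+1}$ those chosen for $\sigma'$. By (4), there are $y\preceq z_j$ and $y'\succ z_{j+1}$ with
$$F_{g_{j+1}}(y)\le-1/k,\qquad F_{g'_j}(y')\le-1/k.$$
We obtain, in order:
$$
\begin{aligned}
(F_{g_{j+1}}-F_{q'})(y)&<\theta &&\text{by the choice of $y$ and (2) for $q'$},\\
(F_{g_{j+1}}-F_{q'})(z_j)&<\theta &&\text{by (5)},\\
(F_{g_{j+1}}-F_{g'_j})(z_j)&<\theta &&\text{by (3) for $g'_j$},\\
(F_{g_{j+1}}-F_{g'_j})(z_{j+1})&<\theta &&\text{by (5)},\\
(F_q-F_{g'_j})(z_{j+1})&<\theta &&\text{by (3) for $g_{j+1}$},\\
(F_q-F_{g'_j})(y')&<\theta &&\text{by (5)}.
\end{aligned}
$$
But (2) and the choice of $y'$ give $(F_q-F_{g'_j})(y')\ge1/k>\theta$, a contradiction.

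Thus $I$ has at most $h-1\le L$ unpaid patterns, and the lemma follows. ∎

## 5. Labels for min-plus products

**Proposition 7.** Let $\mathcal P$ and $\mathcal Q$ be admissible families on $X$. Suppose that each has at most $n$ functions, all values lie in $[0,n]$, and $k\le2n$, where $n\ge2$. Then their members have labels of $O(\sqrt k\log^4 n)$ bits such that
$$\min_{i\in X}\bigl(p(i)+q(i)\bigr)$$
can be computed from the labels of any $p\in\mathcal P$ and $q\in\mathcal Q$.

*Proof.* Weight each family separately by Lemma 5. For each family and each block, number the patterns that occur. We call this number the *name* of the pattern. It has $O(\log n)$ bits.

For a function $f$ in either family, define a set of blocks $T(f)$ from the top down. Start with the two halves of $X$. A block of $T(f)$ is a *leaf* if it is a singleton or if $f$ is typical on it, with respect to its own family. Otherwise add its two halves to $T(f)$. The leaves partition $X$, and Lemma 5 gives
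$$|T(f)|\le2+8L(L+3)\sqrt k.$$

**The labels.** The label of $p\in\mathcal P$ has two lists.

* *Leaf records.* For each leaf $I$ of $T(p)$, store the key $(I,\text{name of }p_I)$ and the value $p(\min I)$.
* *Table records.* For each $I\in T(p)$, consider the functions $q\in\mathcal Q$ such that $I$ is a leaf of $T(q)$ and $m(p,q)\in I$. For each distinct pattern $\sigma=q_I$ among them, store the key $(I,\text{name of }\sigma)$ and the value $\min_{i\in I}(p(i)+\sigma(i))$.

The labels for $\mathcal Q$ are defined symmetrically.

**Decoding.** Match the table records of each label with the leaf records of the other that have the same key. For each match, add the two values. Return the smallest sum.

If a table record of $p$ matches a leaf record of $q$ on $I$, the sum is
$$\min_I(p+q_I)+q(\min I)=\min_I(p+q).$$
The same holds with the roles exchanged. So no sum is smaller than the true minimum.

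Now let $J$ and $I$ be the leaves of $T(p)$ and $T(q)$, respectively, that contain $m(p,q)=m(q,p)$. They are nested, and by symmetry we may assume $J\subseteq I$. Then $I\in T(p)$. So $p$ has a table record for $(I,q_I)$, which matches a leaf record of $q$. This match gives the true minimum.

**Size.** A singleton block has only one pattern. On any other block $I$, the patterns in the table of $p$ belong to $R_p(I)$, taken with respect to $\mathcal Q$. By Lemmas 5 and 6, the number of table records is at most
$$L\,|T(p)|+L(L+1)\sqrt k\,(1+\log n)=O(\sqrt k\log^3n).$$
There are at most $|T(p)|$ leaf records, and every record has $O(\log n)$ bits. The same bounds hold for $\mathcal Q$. ∎

The weights, trees and records are computable in polynomial time directly from their definitions. If the lists are sorted by key, decoding consists of two merges.

## 6. Planar graphs

### Distances through a shortest path

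**Lemma 8.** Let $G$ be a connected unweighted planar graph with $n\ge2$ vertices, and let $\gamma$ be a shortest path with at most $D$ vertices. There are labels of $O(\sqrt D\log^4n)$ bits such that the labels of $u$ and $v$ determine a value in $[d_G(u,v),\infty]$. This value equals $d_G(u,v)$ whenever some shortest $u$–$v$ path meets $\gamma$.

*Proof.* Fix a plane embedding and write $\gamma=s_0s_1\cdots s_r$. Since $\gamma$ is a shortest path, every edge outside $\gamma$ has at most one endpoint on it.

Delete the edges that leave internal vertices of $\gamma$ on its right side, and let $G_1$ be the component containing $\gamma$. Define $G_2$ in the same way with the left side. Let $k\le2D$ be the least power of two with $k\ge\max\{2,r+1\}$. For $\alpha\in\{1,2\}$ and $u\in V(G_\alpha)$, define the profile
$$f^\alpha_u(i)=d_{G_\alpha}(u,s_{\min\{i,r\}}),\qquad i\in X.$$

We claim that $\mathcal F_\alpha=\{f^\alpha_u:u\in V(G_\alpha)\}$ is admissible. Property (A1) is the triangle inequality.

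For (A2), suppose that $\varphi=f^\alpha_u-f^\alpha_v$ satisfies (1) at $a,b,c,d$. The function $\varphi$ is constant on the arc $\{r,\dots,k-1\}$, while cyclically consecutive members of the quadruple have different values. So at most one member lies in that arc, and we may assume $a,b,c,d\le r$.

In $G_\alpha$, one whole side of $\gamma$ borders a single face. We can therefore draw a new vertex $o$ in that face and join it to $s_0,\dots,s_r$, in this cyclic order, without crossings.

Choose shortest paths in $G_\alpha$ from $u$ to $s_a$ and $s_c$, and from $v$ to $s_b$ and $s_d$. The union of the first two contains an $s_a$–$s_c$ path $\pi$, and the union of the last two contains an $s_b$–$s_d$ path $\pi'$. The path $\pi$ forms a cycle with $o$, and the edges $os_b$ and $os_d$ leave $o$ on opposite sides of this cycle. By the Jordan curve theorem, $\pi$ and $\pi'$ share a vertex.

Thus, for some $i\in\{a,c\}$ and $j\in\{b,d\}$, a shortest $u$–$s_i$ path meets a shortest $v$–$s_j$ path. Exchanging their tails gives
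$$f^\alpha_u(j)+f^\alpha_v(i)\le f^\alpha_u(i)+f^\alpha_v(j).$$
This says $\varphi(j)\le\varphi(i)$, contradicting (1). The claim follows.

Apply Proposition 7 to $(\mathcal F_\alpha,\mathcal F_\beta)$ for each of the four pairs $(\alpha,\beta)$. Each vertex stores all labels of its profiles. The decoder returns
$$\min_{\alpha,\beta}\ \min_{i\in X}\bigl(f^\alpha_u(i)+f^\beta_v(i)\bigr),$$
taken over the profiles that exist. Every term is the length of a $u$–$v$ walk in $G$.

Suppose a shortest $u$–$v$ path meets $\gamma$, first at $s_i$ and last at $s_j$. Its part from $u$ to $s_i$ meets $\gamma$ only at its end, so it lies in some $G_\alpha$. Likewise, its part from $s_j$ to $v$ lies in some $G_\beta$. Its middle part can be replaced by a subpath of $\gamma$ of the same length, which lies in $G_\beta$. Hence $f^\alpha_u(i)+f^\beta_v(i)=d_G(u,v)$. ∎

### The recursion

We use the following standard form of the Lipton–Tarjan separator lemma.

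**Separator lemma [LT, Tho].** Given a connected planar graph with $n$ vertices and a rooted spanning tree, one can find in polynomial time three tree paths starting at the root such that deleting their vertices leaves components of at most $n/2$ vertices.

**Proof of Theorem 1.** By storing component numbers, we may assume that $G$ is connected. The case $n=1$ is trivial. Otherwise put
$$D=\left\lceil n^{2/3}/\log^2n\right\rceil.$$

Take a breadth-first search tree. For some residue modulo $D$, the set $Z$ of vertices whose depth has that residue satisfies $|Z|\le n/D$.

At most one component $K$ of $G-Z$ has more than $n/2$ vertices. If $K$ exists, its vertices occupy fewer than $D$ consecutive depths. Apply the separator lemma to $G$ and the search tree, and let $\gamma_1,\gamma_2,\gamma_3$ be the parts of the three root paths at those depths. Each is empty or a shortest path of $G$ with fewer than $D$ vertices. If $K$ does not exist, take all three to be empty.

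Let $S=Z\cup V(\gamma_1)\cup V(\gamma_2)\cup V(\gamma_3)$. Every component of $G-S$ has at most $n/2$ vertices. Indeed, it either lies in a component of $G-Z$ other than $K$, or lies in $K$ and avoids all three root paths.

The label of $u$ consists of:

1. its distances in $G$ to the vertices of $Z$, in a fixed order;
2. its labels from Lemma 8, applied to $G$ and each nonempty $\gamma_i$;
3. if $u\notin S$, the number of its component of $G-S$ and its recursively constructed label in that component.

The decoder takes the minimum of the sums $d_G(u,z)+d_G(z,v)$ over $z\in Z$, the values from Lemma 8, and the recursive answer if $u$ and $v$ lie in the same component of $G-S$.

None of these values is smaller than $d_G(u,v)$. A shortest $u$–$v$ path meets $Z$, meets some $\gamma_i$, or stays in one component of $G-S$. In each case the corresponding value is exact.

Apart from the recursive part, the label has
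$$O\!\left(\frac nD\log n+\sqrt D\log^4n\right)=O(n^{1/3}\log^3n)$$
bits. The number of vertices at least halves at each level, so the sum over all levels obeys the same bound. The construction is deterministic and takes polynomial time, and decoding only scans and merges the stored lists. ∎

## 7. Bounded distances

**Proof of Theorem 2.**

*Upper bound.* Delete the edges longer than $D$ and subdivide the others into unit edges. The result is an unweighted planar graph with $n'=O(nD)$ vertices. Distances at most $D$ between original vertices are preserved, and no distance decreases.

In each component, take a breadth-first search tree and the three root paths from the separator lemma. Cut each root path into *segments* according to the depth ranges $[tD,(t+1)D)$, for $t=0,1,\dots$. Apply Lemma 8 to the component and each segment.

A vertex $u$ keeps its label for a segment, together with an identifier of the segment, only if the segment contains a vertex whose depth is within $D$ of the depth of $u$. It thus keeps at most nine such labels. Then delete the three root paths and recurse on the components, storing component numbers as before.

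The decoder takes the minimum over all segments kept by both vertices, at all levels where they lie in the same component. This is never below the true distance.

Suppose $d(u,v)\le D$ and $u\ne v$, and fix a shortest $u$–$v$ path. At the first level where it meets a root path, it is still a shortest path of the current component. A meeting vertex is within distance $D$ of both $u$ and $v$, so both keep its segment, and Lemma 8 gives the exact distance. There are $O(\log n')$ levels, so the labels have $O(\sqrt D\log^5n')$ bits.

*Lower bound (after [GPPR, AD]).* Let $M$ be a $t\times t$ Boolean matrix. Take the grid on $\{0,\dots,t\}^2$, where the first coordinate is the row. Give vertical edges length $4t$, and horizontal edges in row $r$ length $H_r=4t-2r$. Whenever $M_{rc}=1$, add the diagonal from $(r-1,c)$ to $(r,c-1)$, with length $4t+H_r-1$. The graph is planar. We claim that for $1\le i,j\le t$,
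$$d\bigl((0,j),(i,0)\bigr)=4ti+jH_i-M_{ij}.\tag{6}$$

This length is attained by following column $j$ and then row $i$, cutting the corner if $M_{ij}=1$.

For an arbitrary path, charge $4t$ to each row change and the remaining length of each edge to its column change. There are $i+2e$ row changes for some $e\ge0$, and at least $j$ column changes. The path stays in rows at most $i+e$, so each column change has cost that is positive and at least $H_i-2e-1$. If $e\ge1$, the length therefore exceeds $4ti+jH_i$.

If $e=0$, a column change costs at least $H_i+1$ before the edge that enters row $i$. It costs $H_i-1$ on that edge and $H_i$ afterwards. So the length is below $4ti+jH_i$ only if the path enters row $i$ by the diagonal from $(i-1,j)$, and then it saves at most $1$. This proves (6).

The distances in (6) are at most $8t^2$, and the labels of $2t$ vertices determine all $t^2$ bits of $M$. So some label has $\Omega(t)$ bits. For $D\ge8$, take $t=\lfloor\sqrt{D/8}\rfloor$ and pad with isolated vertices. ∎

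Subdividing this graph gives an unweighted planar graph with $O(t^3)$ vertices. This is the $\Omega(n^{1/3})$ lower bound of [GPPR] that Theorem 1 matches.

## 8. Bounded genus

We use the tree–cotree decomposition [Epp]. If a connected graph is cellularly embedded in a surface of Euler genus $g\ge1$ and $T$ is a spanning tree, then there is a set $E_0$ of $g$ further edges such that cutting the surface along $T\cup E_0$ leaves a disc.

**Proof of Theorem 3.** We may assume that $G$ is connected and cellularly embedded in a surface of Euler genus $g\ge1$. Perturb the edge lengths slightly so that shortest paths become unique and remain shortest for the unit lengths. Call these paths *canonical*. The intersection of two canonical paths is empty or a single subpath.

Let $T$ be the tree of canonical paths from a root, and let $E_0$ be as above. Let $C$ consist of $E_0$ and the root paths to its endpoints. The graph $C$ arises from $T\cup E_0$ by repeatedly removing leaves, so cutting along $C$ also leaves a disc.

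Let $Y$ consist of the root, the endpoints of $E_0$, and the vertices of degree at least three in $C$. Then $|Y|=O(g)$, and $Y$ divides $C$ into $m=O(g)$ arcs, each a canonical path. Cutting along $C$ gives a graph $H$ with $O(n+g)$ vertices, drawn in a polygon with $2m$ sides, two for each arc.

Start with one copy of this polygon. For $m$ rounds, glue a fresh copy to every free side, along the other side that represents the same arc. Gluing two discs along a boundary arc gives a disc, so the resulting graph $\widehat G$ is planar. It has $O_g(n)$ vertices. Its natural projection to $G$ maps edges to edges, and each vertex of $G$ has $O_g(1)$ preimages.

Consider a canonical path that avoids $Y$. It meets each arc in at most one subpath. Lift it to $\widehat G$, starting in the first copy of $H$. Each meeting with an arc requires at most one move to an adjacent copy, so the $m$ rounds provide enough copies for the whole lift. Conversely, every path in $\widehat G$ projects to a walk in $G$ of the same length. Therefore
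$$d_G(u,v)=\min\left\{\min_{y\in Y}\bigl(d_G(u,y)+d_G(y,v)\bigr),\ \ \min_{\hat u,\hat v}d_{\widehat G}(\hat u,\hat v)\right\},$$
where $\hat u$ and $\hat v$ range over the preimages of $u$ and $v$, and all distances use unit lengths.

Each vertex stores its distances to $Y$ and the labels that Theorem 1 gives its preimages in $\widehat G$. This takes $O_g(n^{1/3}\log^3n)$ bits. ∎
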